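# Talagrand's ultimate matching conjecture in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Talagrand conjectured that, whenever $1/\alpha_1+1/\alpha_2=1/2$, a set of $N$ random points in the unit square admits a matching whose horizontal and vertical displacements are $O(\sqrt{\log N/N})$ in the Orlicz norms $\psi_{\alpha_1}$ and $\psi_{\alpha_2}$. We prove this for every pair of finite exponents and disprove it at the endpoint $(2,\infty)$. In all cases we determine the best constant up to a universal factor; at the endpoint it is $(\log\log\log N)^{1/4}$. We also find the sharp form of Shor's matching theorem.

## 1. Introduction

Strassen's transport problem asks for a coupling with a small excess-cost probability $\mathbb P(c(X,Y)>t)$. Yu [15] studied its asymptotics for product measures by reducing it to transport between empirical measures. His finer results concern finite alphabets. For equal atomless marginals, empirical transport is the optimal matching problem and behaves differently [15, §1.5]. We ask how small one matching can make the excess-cost probabilities at all thresholds simultaneously, in the critical dimension two.

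Let $X_1,\dots,X_N$ be independent and uniform in $[0,1]^2$. Let $Y_1,\dots,Y_N$ be either an independent sample of the same kind or deterministic *evenly spread* points. The latter means that the square splits into $N$ sets of area $1/N$, the $i$th lying within $O(N^{-1/2})$ of $Y_i$. For a permutation $\pi$, put
$$m=\log N,\qquad \varepsilon=\sqrt{m/N},\qquad Z(i)=(Z^1(i),Z^2(i))=\frac{Y_{\pi(i)}-X_i}{\varepsilon}.$$
Write $\mathbf E,\mathbf P$ for averages over $i$, and $\mathbb E,\mathbb P$ for those over the sample. Let $\|f\|_{\psi_\alpha}=\inf\{L:\mathbf E\exp(|f/L|^\alpha)\le2\}$ and $\|f\|_{\psi_\infty}=\max|f|$. Define
$$L_N(\alpha_1,\alpha_2)=\min_\pi\max_{j=1,2}\|Z^j\|_{\psi_{\alpha_j}}.$$

Talagrand's **ultimate matching conjecture** [13, Chapter 17] asserts that $L_N(\alpha_1,\alpha_2)$ is bounded by a constant, with high probability, whenever $1/\alpha_1+1/\alpha_2=1/2$.

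### Previous results

With high probability, each row below is achieved by some matching.

| Source | Bound |
|---|---|
| Ajtai–Komlós–Tusnády [1] | $\mathbf E\lvert Z\rvert\le C$, which is sharp |
| Leighton–Shor [8] | $\max\lvert Z\rvert\le Cm^{1/4}$, which is sharp |
| Shor [11] | $\mathbf E\lvert Z^1\rvert\le C$ and $\max\lvert Z^2\rvert\le C$ |
| Talagrand–Yukich [14] | $L_N(2,2)\le C$ |
| Talagrand [12] | $L_N(\alpha,\infty)\le C_\alpha$ for $\alpha<1/2$ |

Limiting constants have since been obtained for the quadratic cost [3], for every fixed power cost [4, 7], and for the maximal distance [5]. These results treat one cost at a time and give no bound uniform in the power. To my knowledge, no case of the planar conjecture was known.

### New results

Throughout, $c,C>0$ are universal constants and $N$ is large.

**Theorem 1.** *Let $2\le\alpha_1\le\alpha_2\le\infty$ and $1/\alpha_1+1/\alpha_2=1/2$. With probability tending to one, uniformly in the exponents,*
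$$c\kappa\le L_N(\alpha_1,\alpha_2)\le C\kappa,\qquad \kappa=\big(\log\min\{\alpha_2,\log\log N\}\big)^{1/4}.$$

Thus the conjecture holds for each pair of finite exponents. It fails at $(2,\infty)$, and no single constant serves all finite pairs.

Taking $\alpha_1=\alpha_2=4$ gives one matching with
$$\mathbf P(|Z|>t)\le2e^{-ct^4}\qquad\text{for all }t>0.$$
This matching attains the bounds of [1] and [8] simultaneously. The lower bound in [8] shows that the exponent $4$ is optimal.

The correct endpoint statement is the following. In particular, it extends the range $\alpha<1/2$ of [12] to all $\alpha<2$.

**Theorem 2.** *Let $G(t)=\log\log(e^e+t)$. There is a universal $K$ such that, with probability tending to one, some matching satisfies*
$$\max|Z^2|\le K,\qquad \mathbf E\exp\frac{|Z^1/K|^2}{G(|Z^1/K|)}\le2. \tag{1}$$
*If instead $G\ge1$ is nondecreasing and $G(t)=o(\log\log t)$, then for every fixed $K\ge1$, with probability tending to one, no matching satisfies (1).*

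### Method

We subdivide recursively, as in [1], and move mass across each new cut. At a fixed location, the accumulated flux is a martingale. The shape of the current cell governs the covariance of the next increment, and we can choose that shape subject to a determinant constraint. When the flux is large, we choose long thin cells tangent to a level curve of the cost. No chaining is used.

A martingale control problem with Bellman equation $\partial_tu=\frac12\sqrt{\det D^2u}$ was identified in [4] as the limit for fixed power costs. Our arguments are nonasymptotic barrier constructions of the same kind, but use no result of [4]. The flux fields are Raviart–Thomas elements [9]. Adapting triangles to a quadratic form is familiar in approximation theory [6]. The telescoping in Section 4 follows the regularized-leader argument of online learning [10].

We will use two elementary inequalities:
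$$\|f\|_{\psi_\alpha}\le2\|f\|_{\psi_{\alpha'}}\quad(2\le\alpha\le\alpha'\le\infty),\qquad \max|f|\le3\|f\|_{\psi_{\log m}}. \tag{2}$$
The first follows from $t^\alpha\le1+t^{\alpha'}$ and Jensen's inequality. The second holds because each index has mass $1/N$.

## 2. Dissections and their flux

We measure the shape of a triangle $U$ of area $|U|$ by
$$\omega_U(\zeta)=\frac1{|U|}\max_{x,y\in U}\langle\zeta,x-y\rangle^2,\qquad \zeta\in\mathbb R^2.$$
A *cut* splits a triangle along a segment from a vertex to the opposite side. Each part contains one endpoint of that side, and we say that it *retains* this vertex.

**Lemma 3.** *Let $q$ be a positive definite quadratic form with $\det q\ge1/9$, and let $T$ be a triangle with $|T|\ge64a>0$. Finitely many successive cuts divide $T$ into triangles $U$ with these properties.*

1. *$a\le|U|\le|T|/8$.*
2. *Either $|U|\le8a$ or $\omega_U\le Cq$.*
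3. *The cuts leading to $U$ form three consecutive, possibly empty, runs $T=U_0\supseteq U_1\supseteq U_2\supseteq U_3=U$. Throughout run $i$, one vertex $O_i\in U_i$ is retained. Moreover, $\omega_{U_i}\le C(\omega_T+q)$.*

*Proof.* After an area-preserving linear map, $q(\zeta)\ge|\zeta|^2/3$. Rotate so that the longest side of $T$ is horizontal. Let $l$ be its length and $h\le l$ the height. Then $\omega_T(\zeta)\ge2(l/h)\zeta_1^2$.

Put $b_0=\max(h,2a/h)$. Cut along the altitude if its foot is at distance at least $b_0$ from both ends of the base. Otherwise leave $T$ whole. Each resulting triangle has the form $W=OAP$, where $OP$ is horizontal of length $b\in[h,l]$, and $A$ lies at height $h$ above a point of $OP$ within $b_0$ of $P$. Also $|W|\ge a$.

Let $W_i=OA_iP_i$ be the dilation of $W$ about $O$ by a factor $t_i$, starting with $t_0=1$. Stop when $|W_i|\le8a$. Until then, set
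$$s_i=\max\Big\{\frac h{8b},\frac{2a}{|W_i|}\Big\}\le\frac14,\qquad t_{i+1}=(1-s_i)t_i.$$
Cut $W_i$ along $A_iP_{i+1}$, and then cut $W_i'=OA_iP_{i+1}$ along $P_{i+1}A_{i+1}$. This leaves $W_{i+1}$ and removes two triangles, of areas $s_i|W_i|$ and $s_i(1-s_i)|W_i|$. The removed triangles and the last $W_i$ form the dissection. They satisfy property 1.

Since $b_0\le8s_ib$, the trapezoid $W_i\setminus W_{i+1}$ has width at most $9s_it_ib$ and height at most $t_ih$. Both removed triangles therefore satisfy
$$\omega_U(\zeta)\le C\Big(\frac{s_ib}h\zeta_1^2+\frac h{s_ib}\zeta_2^2\Big)\le C\Big(\frac lh\zeta_1^2+\zeta_2^2\Big).$$
If $s_i=h/(8b)$, the first bound gives $\omega_U\le Cq$. Otherwise $|U|\le2a$. This proves property 2.

The second bound also holds for $W_i$ and $W_i'$. For property 3, take as runs the altitude cut, the subsequent cuts retaining $O$, and the cut that removes $U$. ∎

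Let $\mu$ be a measure that does not charge the cuts, and write $\rho_U=\mu(U)/|U|$. When $U$ is cut into $U',U''$, retaining $O',O''$, associate with the cut the vector field
$$\tfrac12(\rho_{U'}-\rho_U)(x-O')1_{U'}+\tfrac12(\rho_{U''}-\rho_U)(x-O'')1_{U''}.$$
It is tangent to $\partial U$, and its normal component is constant on each side of the cut. The two outgoing fluxes are $(\rho_{U'}-\rho_U)|U'|$ and $(\rho_{U''}-\rho_U)|U''|$, which sum to zero. Its distributional divergence is therefore $\rho_{U'}1_{U'}+\rho_{U''}1_{U''}-\rho_U1_U$.

These fields telescope along a run. On a piece $U$ of Lemma 3, the total field of the dissection is
$$\frac12\sum_{i=1}^3(\rho_{U_i}-\rho_{U_{i-1}})(x-O_i). \tag{3}$$
Thus an arbitrarily large change of shape costs only three terms.

## 3. A convex potential

Fix $m^{-1/5}\le\theta\le1/4$. Let $1/\alpha_1=\frac12-\theta$ and $1/\alpha_2=\theta$. The conjugate exponents satisfy $1/\beta_1=\frac12+\theta$ and $1/\beta_2=1-\theta$. For $p=(\lambda_1,\lambda_2)$ put
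$$u=1+|\lambda_1|^{\beta_1},\qquad w=|\lambda_2|^{\beta_2},\qquad r=r(p)=u+w.$$
Call $r(p)$ the *level* of $p$. The set $\mathcal P=\{r\le m\}$ is compact and convex.

Write $[\zeta]_R=(R^{-1/\beta_1}\zeta_1,R^{-1/\beta_2}\zeta_2)$ and $p\wedge\zeta=\det(p,\zeta)$. The cell shape assigned to $p$ is
$$q_p(\zeta)=r\,|[\zeta]_r|^2+r^{-1}(p\wedge\zeta)^2.$$
If $\xi=[p]_r$, then $\det q_p=r^{-1}+|\xi|^2$. Since $r^{-1}+|\xi_1|^{\beta_1}+|\xi_2|^{\beta_2}=1$, we get $\det q_p\ge1/9$. Also, $|\lambda_j|\le r^{1/\beta_j}$ gives
$$q_p(\zeta)\le3\big(r^{2/\alpha_1}\zeta_1^2+r^{2/\alpha_2}\zeta_2^2\big). \tag{4}$$

We treat two cases together:

- **Case I**, for Theorem 1: $\sigma(u)=1/\theta$.
- **Case II**, for Theorem 2: $\sigma(u)=\log^2(eu)$.

Put $\ell(u)=\log(2+\sigma(u))$ and
$$\Lambda_0=200r+\int_1^r\Big(1-\frac1{\log(es)}\Big)ds+u\log\Big(1+\frac{u\sigma(u)}r\Big),\qquad \Lambda=\Lambda_0+\frac{r^2}m.$$
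The function $\Lambda$ is even and $C^1$. Since $u\le r$ and $\Lambda(0)\ge\log(1+\sigma(1))$,
$$\Lambda(p)-\Lambda(0)\le Cr+|\lambda_1|^{\beta_1}\ell(u)\qquad(p\in\mathcal P). \tag{5}$$
Let $B(p',p)=\Lambda(p')-\Lambda(p)-\langle\nabla\Lambda(p),p'-p\rangle$.

**Lemma 4.** *The function $\Lambda$ is strictly convex. Given $p,p',p''\in\mathcal P$, let $R$ be their largest level, and put*
$$\bar B=B(p',p)+B(p'',p'),\qquad Q=q_p+q_{p'}.$$
*Call the triple regular if all three levels are at least $R/2$.*

1. *In all cases, $Q(p')+Q(p''-p')\le CR^2$.*
2. *If the triple is not regular, then $\bar B\ge c(\theta R+R^2/m)$.*
3. *If it is regular, then $Q(p''-p')\le CR\bar B$ and $Q(p')\le CR(1+\bar B)$.*

*Proof.* We first bound the Hessian of $\Lambda_0$ off the coordinate axes. Write
$$f(u,r)=u\log(1+u\sigma/r),\qquad t=\frac{u\sigma}{r+u\sigma},\qquad E=1+\frac{u\sigma'}{\sigma}.$$
In both cases $1\le E\le3$ and $E'\ge-2/u$. Differentiation gives
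$$f_r=-\frac{ut}r\ge-1,\qquad f_u=\log(1+u\sigma/r)+Et\ge0,$$
$$f_{rr}\ge\frac{ut}{r^2},\qquad |f_{ur}|\le\frac{4t}r,\qquad f_{uu}\ge-\frac2u.$$
As functions of $\lambda_1$ and $\lambda_2$, respectively, $u$ and $w$ satisfy
$$u''\ge\tfrac49r^{-2\theta},\qquad u'^2\le4uu'',\qquad w''\ge\theta w^{2\theta-1},\qquad w'^2\ge w^{2\theta}.$$
Put $\dot u=u'\zeta_1$ and $\dot r=u'\zeta_1+w'\zeta_2$. The Hessian of $f$ in direction $(\dot u,\dot r)$ is at least $ut\dot r^2/(2r^2)-34\dot u^2/u$. Since $34\dot u^2/u\le136u''\zeta_1^2$, the chain rule yields
$$D^2\Lambda_0[\zeta]\ge u''\zeta_1^2+w''\zeta_2^2+\Big(\frac{ut}{2r^2}+\frac1{r\log^2(er)}\Big)\dot r^2.$$

We claim that the right side is at least $c\,uw^{2\theta}r^{-2}\zeta_2^2$. If $u\le\theta r$, the $w''$ term suffices. Otherwise the coefficient of $\dot r^2$ is at least $cu/r^2$. Indeed, if $u\sigma\ge r$, which is now automatic in Case I, then $t\ge1/2$. In the remaining case $u\log^2(eu)<r$, so $u/r\le C/\log^2(er)$. The claim then follows from
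$$\frac u{r^2}(w'\zeta_2)^2\le\frac{2u}{r^2}\dot r^2+\frac2u\dot u^2.$$

If $w\ge\theta^2r$, then $w^{2\theta}\ge cr^{2\theta}$. If $w<\theta^2r$, then $\theta w^{2\theta-1}\ge r^{2\theta-1}$. In either case,
$$CD^2\Lambda_0[\zeta]\ge r^{-2\theta}\zeta_1^2+(\theta+u/r)r^{2\theta-1}\zeta_2^2.$$
Using $u\ge1$, $\lambda_1^2\le ur^{2\theta}$ and $\lambda_2^2\le r^{2-2\theta}$, we obtain
$$CD^2\Lambda_0[\zeta]\ge(1+\theta r)|[\zeta]_r|^2+r^{-2}(p\wedge\zeta)^2. \tag{6}$$

Along the segment from $p$ to $p'$, the level is at most $R$, and the wedge product with $p'-p$ is constantly $p\wedge p'$. The coefficients in (6) decrease with $r$. Integrating along the segment, and adding the contribution of $r^2/m$, gives
$$CB(p',p)\ge(1+\theta R)|[p'-p]_R|^2+\frac{(p\wedge p')^2}{R^2}+\frac{(r(p')-r(p))^2}m. \tag{7}$$
Segments contained in an axis are covered by continuity. This proves strict convexity.

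Part 1 follows from (4). For the other parts, let $\xi,\xi',\xi''\in[-1,1]^2$ be $[p]_R,[p']_R,[p'']_R$. Then
$$p\wedge p'=R^{3/2}\xi\wedge\xi',\qquad r(p)=1+R(|\xi_1|^{\beta_1}+|\xi_2|^{\beta_2}).$$
In a nonregular triple, two consecutive levels differ by at least $R/4$. The corresponding $\xi$'s are at distance at least $c$, so (7) gives part 2.

For a regular triple,
$$Q(\zeta)\le CR\big(|[\zeta]_R|^2+R(\xi\wedge[\zeta]_R)^2+R(\xi'\wedge[\zeta]_R)^2\big).$$
By (7), part 3 follows once we show $R(\xi\wedge\xi'')^2\le C\bar B$. If $R\le4$, use $|\xi\wedge\xi''|\le\sqrt2|\xi-\xi''|$. If $R>4$, then $|\xi'|\ge c$, and we use the identity
$$(\xi\wedge\xi'')\xi'=(\xi\wedge\xi')\xi''+(\xi'\wedge\xi'')\xi.\qquad∎$$

## 4. Adaptive transport in a triangle

Define a convex function $\Upsilon$ on $[0,\infty)$ by
$$\Upsilon(t)=(t/\sqrt\ell)^{\alpha_1}\ \text{ in Case I},\qquad \Upsilon(t)=\int_0^t\frac{s\,ds}{\log\log(e^e+s)}\ \text{ in Case II}.$$
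In Case I, $\ell$ is constant. In Case II, $\Upsilon(t)$ lies between $1/2$ and $1$ times $t^2/\log\log(e^e+t)$.

Put $\Phi(z)=\exp(\Upsilon(|z^1|)+|z^2|^{\alpha_2})$. Let $\mathcal T_K$ be the optimal transport cost for $\Phi((y-x)/(K\varepsilon))$. Gluing of couplings, convexity and Jensen's inequality give
$$\mathcal T_{2K}(\mu,\nu)\le\tfrac12\mathcal T_K(\mu,\rho)+\tfrac12\mathcal T_K(\rho,\nu),\qquad \mathcal T_{tK}\le\mathcal T_K^{1/t}\quad(t\ge1). \tag{8}$$

**Proposition 5.** *Let $T_0$ be a triangle of area $1$ and diameter at most $2$. Let $\mu$ be the empirical measure of $N$ independent uniform points in $T_0$. There are a universal $K$ and an event $\mathcal G'$ of probability at least $1-2/N$ such that*
$$\mathbb E\big[1_{\mathcal G'}\,\mathcal T_K(\mu,1_{T_0}dx)^2\big]\le C.$$

*Proof.* **Step 1: the construction.** For a universal $C_0\ge1$, with probability at least $1-1/N$, every triangle $U\subseteq T_0$ of area at least $\varepsilon^2$ satisfies
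$$\sqrt{N|U|}\,|\rho_U-1|\le C_0\sqrt m. \tag{9}$$
To see this, dilate $U$ about its incentre by $1\pm N^{-2}$ and round the vertices to a grid of mesh $N^{-4}$. This sandwiches $U$ between two of $N^C$ fixed triangles, with area error $O(N^{-2})$. Apply Bernstein's inequality to their intersections with $T_0$, and take a union bound.

Set $a=4C_0^2\varepsilon^2$. Let $\eta>0$ be a small universal constant, chosen in Step 4. Until then, constants do not depend on $\eta$.

Start with the cell $T_0$ and the field $v_0=0$. A cell is *terminal* if its area is less than $64a$. For a nonterminal cell $T$ of generation $k$, with centroid $c_T$, let $p_T$ maximize over $\mathcal P$ the function
$$\langle p,\eta v_k(c_T)/\varepsilon\rangle-\Lambda(p)-\frac kmr(p).$$
Dissect $T$ by Lemma 3 with $q=q_{p_T}$. The pieces belong to generation $k+1$. Add the fields (3) to $v_k$ to obtain $v_{k+1}$.

On a cell $T$ of generation $k$, the field $v_k$ is affine with gradient $\frac12(\rho_T-1)I$. The construction ends within $m$ generations. Its final field $v$ satisfies
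$$\operatorname{div}v=\rho-1_{T_0}, \tag{10}$$
where $\rho=\rho_T$ on each terminal cell $T$.

Let $\mathcal F_k$ record which points lie in which cells through generation $k$. This finite $\sigma$-field determines $v_k$ and the next dissections. Given $\mathcal F_k$, the points are independent and uniform in their current cells.

Let $\mathcal G$ be the event that (9) holds for all triangles occurring in the construction. It belongs to the final $\sigma$-field $\mathcal F_\infty$, and $\mathbb P(\mathcal G)\ge1-1/N$. On $\mathcal G$, all their densities lie in $[1/2,3/2]$.

**Step 2: one location.** Fix $x$ outside the finitely many possible cuts. Let $T_0\supset\dots\supset T_\tau$ be the cells containing it. Put $p_k=p_{T_k}$ for $k<\tau$, so that $p_0=0$. Set $p_{-1}=0$, and let $p_\tau=p$ be an *arbitrary* point of $\mathcal P$. Write
$$r_k=r(p_k),\quad B_k=B(p_{k+1},p_k),\quad \bar B_k=B_{k-1}+B_k,\quad Q_k=q_{p_{k-1}}+q_{p_k}.$$
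Sums over $k$ run over $0\le k<\tau$.

For such $k$, the cell $T_k$ is nonterminal, so $\omega_{T_k}\le Cq_{p_{k-1}}$. For $k=0$ this holds because $q_0(\zeta)=|\zeta|^2$. Hence the chain $T_k=U_0\supseteq\dots\supseteq U_3=T_{k+1}$ satisfies $\omega_{U_i}\le CQ_k$. Define
$$g_{k,i}=\sqrt{N|U_i|}\,(\rho_{U_i}-\rho_{U_{i-1}}),\qquad g_k=\sum_{i=1}^3|g_{k,i}|,\qquad H_k=\sum_{j=0}^k4^{j-k}g_j^2.$$
The quantities $G_k=\sqrt{N|T_k|}(\rho_{T_k}-1)$ satisfy $G_0=0$ and $|G_{k+1}|\le|G_k|/\sqrt8+g_k$. Thus $G_k^2\le8H_k$.

Put $z_k=\eta v_k(x)/\varepsilon$, $D_k=z_{k+1}-z_k$ and $e_k=z_k-\eta v_k(c_{T_k})/\varepsilon$. By (3) and the gradient formula,
$$D_k=\frac\eta{2\sqrt m}\sum_{i=1}^3g_{k,i}\frac{x-O_i}{\sqrt{|U_i|}},\qquad e_k=\frac\eta{2\sqrt m}G_k\frac{x-c_{T_k}}{\sqrt{|T_k|}}. \tag{11}$$
Consequently,
$$E_k:=\langle p_{k+1}-p_k,D_k+e_k\rangle\le C\eta\sqrt{H_kQ_k(p_{k+1}-p_k)/m}. \tag{12}$$

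Let $F_k(p)=\langle p,z_k\rangle-\Lambda(p)-kr(p)/m$. The point $p_k$ maximizes $F_k-\langle\cdot,e_k\rangle$ on $\mathcal P$. First-order optimality and convexity of $r$ give
$$F_k(p_{k+1})\le F_k(p_k)+\langle p_{k+1}-p_k,e_k\rangle-B_k.$$
Therefore
$$F_{k+1}(p_{k+1})-F_k(p_k)\le\langle p_k,D_k\rangle+E_k-B_k-r_{k+1}/m. \tag{13}$$

**Step 3: deterministic error bounds.** Put $H_k^+=(H_k-\theta^2m)_+$, and apply Lemma 4 to $(p_{k-1},p_k,p_{k+1})$. If this triple is regular, then (12) gives
$$E_k\le C\eta(\bar B_k+r_kH_k/m).$$
Otherwise,
$$E_k\le C\eta R\sqrt{H_k/m}\le C\eta(\theta R+R^2/m+H_k^+)\le C\eta(\bar B_k+H_k^+).$$
In both cases Lemma 4 also gives
$$V_k:=\frac{Q_k(p_k)+r_k}m\le C\Big(\bar B_k+\frac{r_k}m\Big). \tag{14}$$

Next, $H_k=g_k^2+H_{k-1}/4$, with $H_{-1}=0$. For a regular triple, $r_k\le2r_{k-1}$. For a nonregular triple,
$$r_kH_{k-1}/m\le\theta^2R+H_{k-1}^+\le C\bar B_k+H_{k-1}^+.$$
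Summing and absorbing half of the left side, we find
$$\sum_k\frac{r_kH_k}m\le2\sum_k\frac{r_kg_k^2}m+C\sum_k(\bar B_k+H_k^+).$$
The weights defining $H_k$ sum to at most $4/3$, and $\frac34\theta^2m\ge\sqrt m$. Hence $\sum_kH_k^+\le\frac43\sum_k(g_k^2-\sqrt m)_+$.

Put
$$\hat g_k=\min(g_k,6C_0\sqrt m),\qquad W_k=\frac{r_k}m\hat g_k^2+(\hat g_k^2-\sqrt m)_+.$$
On $\mathcal G$ we have $\hat g_k=g_k$, so there is a universal $C_1$ with
$$\sum_kE_k\le C_1\eta\sum_k(B_k+W_k). \tag{15}$$

**Step 4: an exponential supermartingale.** Condition on $\mathcal F_k$, and suppose that $k<\tau$ and $\rho_{T_k}\le3/2$. Then $g_{k,i}$ is a sum of independent centred terms, each bounded by $m^{-1/2}$, with total variance at most $3/2$. Thus
$$\mathbb E[e^{tg_{k,i}}\mid\mathcal F_k]\le e^{2t^2}\qquad(|t|\le\sqrt m). \tag{16}$$
By (11), $\langle p_k,D_k\rangle=\sum_it_ig_{k,i}$, with $\mathcal F_k$-measurable coefficients satisfying $t_i^2\le C\eta^2Q_k(p_k)/m\le C\eta^2m$. For small $\eta$, Hölder's inequality gives
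$$\mathbb E[e^{2\langle p_k,D_k\rangle}\mid\mathcal F_k]\le e^{C\eta^2V_k}.$$
Inequality (16) also gives Gaussian tails up to any fixed multiple of $\sqrt m$, so $\mathbb E[e^{c\hat g_k^2}\mid\mathcal F_k]\le2$. We have both $W_k\le2\hat g_k^2$ and $W_k\le(r_k/m)(\hat g_k^2+\hat g_k^6)$. Using $e^t\le1+te^t$, we obtain, for small $\eta$,
$$\mathbb E[e^{2C_1\eta W_k}\mid\mathcal F_k]\le e^{C\eta r_k/m}.$$

For a sufficiently large universal $C_2$, define
$$M(x)=\sum_k\big(\langle p_k,D_k\rangle+C_1\eta W_k-C_2\eta V_k\big).$$
This does not depend on the arbitrary endpoint $p_\tau$. By Cauchy–Schwarz, each summand has conditional exponential moment at most one when $\rho_{T_k}\le3/2$. Omitting the other summands does not change $M$ on $\mathcal G$. Hence
$$\mathbb E[1_{\mathcal G}e^{M(x)}]\le1. \tag{17}$$

Now sum (13). Use (14), (15) and $\sum_kr_k\le\sum_kr_{k+1}$, which holds because $r_0=1$. For small enough $\eta$ the error terms are absorbed. On $\mathcal G$ we get, for every $p=p_\tau\in\mathcal P$,
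$$\langle p,z_\tau\rangle+\frac12\sum_kB_k\le M(x)+\Lambda(p)-\Lambda(0)+r(p). \tag{18}$$
Fix this $\eta$.

**Step 5: the flux and the terminal cells.** Let $\mathcal G'=\mathcal G\cap\{\int_{T_0}e^M\le N\}$ and $s(x)=1+M(x)_+$. By (17),
$$\mathbb P(\mathcal G')\ge1-2/N,\qquad \mathbb E\Big[1_{\mathcal G'}\int_{T_0}e^s\Big]\le C. \tag{19}$$
We work on $\mathcal G'$, which belongs to $\mathcal F_\infty$.

Let $R=\max(r_{\tau-2},r_{\tau-1})$. Since $\omega_{T_\tau}\le CQ_{\tau-1}$, (4) shows that the extent of $T_\tau$ in coordinate $j$ is at most $C\varepsilon R^{1/\alpha_j}$.

Take $p=0$ in (18). If $(p_{\tau-2},p_{\tau-1},0)$ is regular, then $R\le2$. Otherwise Lemma 4 gives $\theta R\le Cs(x)$. Since $\theta^{-\theta}\le C$, in both cases
$$\operatorname{width}(T_\tau)\le C\varepsilon m^{1/\alpha_1},\qquad \operatorname{height}(T_\tau)\le C\varepsilon\min\{m,s(x)\}^{1/\alpha_2}. \tag{20}$$

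If $s=s(x)\le3m$, apply (18) and (5) to
$$p=\big(\pm(s/(4\ell(s)))^{1/\beta_1},0\big)\qquad\text{and}\qquad p=\big(0,\pm(s/4)^{1/\beta_2}\big).$$
These points lie in $\mathcal P$, and they give
$$|v^1(x)|\le C\varepsilon s^{1/\alpha_1}\ell(s)^{1/\beta_1},\qquad |v^2(x)|\le C\varepsilon s^{1/\alpha_2}. \tag{21}$$
These bounds also hold when $s(x)>3m$. Indeed, $T_\tau$ has area greater than $1/N$, so it contains a point $x'$ with $M(x')\le2m$. Then (21) holds at $x'$, and by (20) the oscillation of $v^j$ on $T_\tau$ is at most $C\varepsilon m^{1/\alpha_j}$.

In Case I, $\ell^{1/\beta_1}\le C\sqrt\ell$. In Case II, $s^{1/\alpha_1}\ell(s)^{1/\beta_1}\le C\sqrt{s\ell(s)}$. In both cases (21) implies, for a universal $K$,
$$\Phi\big(2v(x)/(K\varepsilon)\big)\le e^{s(x)}. \tag{22}$$

**Step 6: the couplings.** We use the superposition principle [2, Theorem 8.2.1]. Suppose a weakly continuous family of probability measures solves $\partial_t\rho_t+\operatorname{div}(b_t\rho_t)=0$, with $b$ bounded and Borel. Then there is a random absolutely continuous path with $\gamma_t\sim\rho_t$ and $\dot\gamma_t=b_t(\gamma_t)$ for almost every $t$.

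By (10), this applies to $\rho_t=(1-t)\rho+t1_{T_0}$ and $b_t=v/\rho_t$. On $T_0$ we have $1/2\le\rho_t\le3/2$. Jensen's inequality along the path and (22) yield
$$\mathcal T_K(\rho,1_{T_0}dx)\le\tfrac32\int_{T_0}e^s. \tag{23}$$

It remains to couple $\mu$ with $\rho$. Condition on $\mathcal F_\infty$. A terminal cell $T$, of width $l$, contains $n\ge m$ independent uniform points. Let $F$ and $F_n$ be the true and empirical distribution functions of their first coordinates. Couple their empirical measure with the uniform law on $T$ so that the first coordinates are coupled by quantiles.

The triangular density satisfies $F'\ge2\sqrt{F(1-F)}/l$. Thus $(\arcsin\sqrt F)'\ge1/l$ on its support. By Jensen's inequality, the relative entropy between Bernoulli laws with parameters $\sin^2\vartheta$ and $\sin^2\vartheta'$, where $\vartheta,\vartheta'\in[0,\pi/2]$, is at least
$$-2\log\cos(\vartheta-\vartheta')\ge(\vartheta-\vartheta')^2.$$
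Chernoff's bound therefore gives
$$\mathbb P\big(|F_n^{-1}(y)-F^{-1}(y)|>tl\big)\le2e^{-nt^2}\qquad(0<y<1).$$
If $\Delta$ is the displacement in this coupling, then $\exp(n|\Delta^1|^2/(2l^2))$ has mean at most $3$.

Since $|\Delta^1|\le l$ and $\alpha_1\ge2$, (20) gives, for large $K$ and in both cases,
$$\Upsilon\Big(\frac{|\Delta^1|}{K\varepsilon}\Big)\le\frac{n|\Delta^1|^2}{2l^2},\qquad \Big|\frac{\Delta^2}{K\varepsilon}\Big|^{\alpha_2}\le\inf_Ts.$$
Summing over the terminal cells, we get $\mathbb E[\mathcal T_K(\mu,\rho)\mid\mathcal F_\infty]\le\frac92\int_{T_0}e^s$ on $\mathcal G'$. Together with (8), (19) and (23), this proves the proposition with constant $4K$. ∎

## 5. The upper bounds

**Theorem 1.** By (2), we may assume $\alpha_2\le\log m$. Use Case I with $\theta=1/\alpha_2$, so that $\ell\asymp\kappa^4$. Put $J=\lceil\sqrt\ell\,\rceil$ and $n=\lfloor m^{1/8}\rfloor$.

Divide the square into rectangles of width $1/(Jn)$ and height $1/n$, and halve each along a diagonal. This gives $I=2Jn^2$ triangles. By Chebyshev's inequality, outside an event of probability $I^2/(Jm)=o(1)$, all of them satisfy
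$$|\rho_T-1|\le\sqrt J\,\varepsilon.$$
The piecewise constant density $(\rho_T)$ can then be transported to Lebesgue measure with displacement at most $C\sqrt J\varepsilon\le C\kappa\varepsilon$. To do so, apply the distribution function of the first coordinate and the conditional distribution function of the second.

Condition on the numbers $N_T$ of points in the triangles. The map $(x^1,x^2)\mapsto\sqrt2(Jnx^1,nx^2)$ turns each triangle into one covered by Proposition 5, with
$$\varepsilon_T=\sqrt{\log N_T/N_T}\le Cn\sqrt J\,\varepsilon.$$
After mapping back, the horizontal and vertical scales in its cost are at most
$$\frac{C\sqrt\ell\,\varepsilon_T}{Jn}\le C\kappa\varepsilon\qquad\text{and}\qquad \frac{C\varepsilon_T}n\le C\kappa\varepsilon.$$

All $I$ good events hold with probability $1-o(1)$. The costs multiplied by the indicators of these events are independent and have bounded second moments. Their weights $N_T/N$ are at most $2/I$. By Chebyshev's inequality, their weighted sum is at most $C$ with probability $1-O(1/I)$.

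Gluing gives a coupling of the empirical measure of $X$ with Lebesgue measure whose displacement $\Delta$ satisfies
$$\int\exp\Big(\Big|\frac{\Delta^1}{C\kappa\varepsilon}\Big|^{\alpha_1}+\Big|\frac{\Delta^2}{C\kappa\varepsilon}\Big|^{\alpha_2}\Big)\le C.$$
The same holds for $Y$, by the same argument or because it is evenly spread. Glue again and enlarge the scale, as in (8), until the integral is at most $2$. By Birkhoff's theorem, a coupling of two $N$-point empirical measures is a mixture of permutations. Some permutation therefore satisfies the same bound, and $L_N\le C\kappa$.

**Theorem 2.** Repeat the argument in Case II, with $\theta=1/\log m$ and $J=1$. It gives a permutation with $\mathbf E\Phi(Z/C)\le2$. By (2), $\max|Z^2|\le3C$. Since $\Upsilon(2t)\ge t^2/\log\log(e^e+t)$, we obtain (1). ∎

## 6. The lower bounds

We condition on $Y$. All estimates in this section are uniform in $Y$. Put $\chi(t)=\min(t,t^2)$ for $t\ge0$.

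We first show that the local averages of the displacement of any matching must fluctuate at every scale.

**Lemma 6.** *With probability $1-o(1)$ there is a filtration $(\mathcal A_k)_{0\le k\le n}$ on $\{1,\dots,N\}$, with $n\asymp m/\log m$, having the following property. For any permutation with $\max|Z|\le m^2$, put $Z_k=\mathbf E[Z\mid\mathcal A_k]$ and $D_k=Z_{k+1}-Z_k$. Then, on every atom of $\mathcal A_k$ with $k<n$,*
$$\mathbf E[\chi(|HD_k|)\mid\mathcal A_k]\ge\frac{c|\det H|}n \tag{24}$$
*for every $2\times2$ matrix $H$ with $\|H\|\le m^{1/4}$ and $|\det H|\ge m^{-3/2}$.*

*Proof.* Put $J=\lceil\log_2m\rceil$. Generation $k$ consists of the dyadic squares of side $2^{-20Jk}$. Let $n$ be the last generation whose side is at least $N^{-1/8}$, so $n\asymp m/J$. Let $\mathcal A_k$ record the square of generation $k$ containing $X_i$. With probability $1-o(1)$, every such square $T$ contains $(1+O(N^{-1/4}))N|T|$ points.

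Choose a $1/m$-net $\mathcal M$, of size at most $m^C$, in the set of matrices with $|\det M|=1$ and $\|M\|\le m$. Such matrices satisfy $\|M^{-1}\|=\|M\|$. Fix a nonzero smooth function $\varphi$ compactly supported in $(0,1)^2$.

Consider $M\in\mathcal M$ and a square $T$ of generation $k<n$, with side $d$. For the $J$ scales $h=2^{-j}d$, $5J<j\le6J$, put
$$\varphi_{h,z}(x)=h\varphi(M^{-1}x/h-z),\qquad S_{h,z}=\sum_i\big(\varphi_{h,z}(Y_i)-\varphi_{h,z}(X_i)\big).$$
We use only those $z\in\mathbb Z^2$ for which $hM(z+[0,1]^2)$ lies in the square of side $d/2$ concentric with $T$. There are $\asymp d^2/h^2$ of them.

Condition on which $X_i$ lie in $T$, their number being $\asymp Nd^2$. Then $S_{h,z}$ has variance $\asymp Nh^4$ and fourth central moment at most $CN^2h^8$. By Hölder's inequality,
$$\mathbb E|S_{h,z}|\ge\tfrac12\mathbb E|S_{h,z}-\mathbb ES_{h,z}|\ge c\sqrt N h^2.$$
Moving one point changes $\sum_z|S_{h,z}|$ by at most $Ch$. The bounded differences inequality gives
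$$\sum_z|S_{h,z}|\ge c\sqrt N d^2, \tag{25}$$
except with probability $e^{-cd^2/h^2}\le e^{-cm^{10}}$. By a union bound, (25) holds for all $M,T,h$ with probability $1-o(1)$. The rest of the proof is deterministic.

Let $f=\sum_{h,z}\operatorname{sign}(S_{h,z})\varphi_{h,z}$ and $\xi=M^{\mathsf T}\nabla f$. Then
$$|\xi|\le CJ,\qquad \int_T\xi=0,\qquad \int_T|\xi|^2\le CJd^2.$$
For the last bound, the contributions of scales $h'<h$ have inner product at most $Cd^2h'/h$ in absolute value. Indeed, the gradient of a smaller bump has mean zero, and the larger-scale contribution oscillates by at most $Ch'/h$ on its support.

Also $\|D^2f\|\le Cm^8/d$, and $\xi$ oscillates by at most $Cm^{-13}$ on each square of generation $k+1$. Let $\bar\xi(i)$ be the Lebesgue average of $\xi$ on the square of that generation containing $X_i$. Write $\mathbf E_T$ for the average over indices with $X_i\in T$. The estimates on the counts give
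$$|\bar\xi|\le CJ,\qquad \mathbf E_T|\bar\xi|^2\le CJ,\qquad |\mathbf E_T\bar\xi|\le CJN^{-1/4}.$$

By (25), every permutation satisfies $\sum_i(f(Y_{\pi(i)})-f(X_i))\ge cJ\sqrt N d^2$. If $\max|Z|\le m^2$, only indices with $X_i\in T$ contribute. Taylor's formula gives
$$\mathbf E_T\langle\xi(X_i),M^{-1}Z\rangle\ge cJ/\sqrt m-Cm^{12}\varepsilon/d.$$
Since $|M^{-1}Z|\le m^3$, replacing $\xi(X_i)$ by $\bar\xi$ costs $O(m^{-10})$. We may then replace $Z$ by $Z_{k+1}$ exactly. Subtracting $Z_k$ costs $O(Jm^3N^{-1/4})$. Hence
$$\mathbf E_T\langle\bar\xi,M^{-1}D_k\rangle\ge cJ/\sqrt m.$$

Given $H$, put $\lambda=|\det H|^{1/2}\le m^{1/4}$. The matrix $\lambda H^{-1}$ has determinant $\pm1$ and norm at most $m$. Choose $M\in\mathcal M$ within $1/m$ of it. Then $\lambda|M^{-1}D_k|\le2|HD_k|$, so
$$\mathbf E_T\big[|\bar\xi|\,|HD_k|\big]\ge c\lambda J/\sqrt m.$$
Finally, $\chi(t)\ge bt-b^2$ for $0\le b\le1$. Apply this with $b=c'\lambda|\bar\xi|/\sqrt m$ and a sufficiently small $c'$. We get $\mathbf E_T\chi(|HD_k|)\ge c\lambda^2J/m$, which is (24). ∎

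Such a martingale cannot have one bounded coordinate and one subgaussian coordinate with constants independent of $N$. The next proposition quantifies this by means of a logarithmic barrier.

**Proposition 7.** *There is a universal $\Theta_0$ such that the following holds on the event of Lemma 6. Let $\Theta_0\le\Theta\le\log m$ and $1\le L_1,L_2\le\Theta$. If a permutation satisfies*
$$\mathbf Ee^{t|Z^1|/L_1}\le2e^{t^2},\qquad \mathbf Ee^{t|Z^2|/L_2}\le e^{5t}\qquad(1\le t\le e^\Theta), \tag{26}$$
*then $L_1L_2\ge c\sqrt{\log\Theta}$.*

*Proof.* Taking $t=1$ shows that $\max|Z|\le m^2$, so Lemma 6 applies. By Jensen's inequality, (26) also holds for every $Z_k$. Put
$$V=21,\qquad x_k=\frac{Z_k^1}{L_1},\qquad y_k=\frac{Z_k^2}{L_2}-\frac{Vk}n.$$

**Choice of scale.** The function
$$h(t)=\max_{0\le k\le n}\frac1t\log\mathbf Ee^{ty_k}$$
is nondecreasing and takes values in $[-5,5]$ on $[1,e^\Theta]$. By the pigeonhole principle, there is $\lambda$ such that
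$$e^{\Theta/16}\le\lambda\le e^{\Theta/8}/10,\qquad h(10\lambda)\le h(\lambda)+\delta,\qquad \delta=C/\Theta\le1.$$
Put $y_*=h(\lambda)+2\delta$ and $\nu=\sqrt{\lambda\delta}$. For large $\Theta_0$ we have $\nu^2\ge\sqrt\lambda$. The definitions give
$$\max_k\mathbf Ee^{\lambda(y_k-y_*)}=e^{-2\nu^2},\qquad \max_k\mathbf Ee^{10\lambda(y_k-y_*)}\le e^{-10\nu^2}. \tag{27}$$
Since $y_*\ge-5$, (26) also gives
$$\mathbf P(y_n\ge y_*-1)\le\mathbf P(Z_n^2/L_2\ge15)\le e^{-10\nu^2}. \tag{28}$$

**The barrier.** Let $\gamma=c_0\nu^2/(L_1L_2)^2$, where the universal constant $c_0\le1$ is chosen below. For large $\Theta_0$, we have $1\le\gamma\le\nu^2$. Define
$$\phi(y)=-\gamma\log\big(1+\lambda(y_*-y)/\gamma\big)\qquad\text{for }y\le y_*+\frac\gamma{2\lambda},$$
and continue $\phi$ affinely with slope $2\lambda$. This function is increasing, convex and $C^1$, with $\phi(y_*)=0$ and $\phi(y)\ge\lambda(y-y_*)$.

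Put $U_k=\exp(\pm\nu x_k+\phi(y_k))$. By (27) and $\cosh\ge1$, we can choose the sign and an index $k_0$ so that
$$\mathbf EU_{k_0}\ge e^{-2\nu^2}.$$

We claim that
$$\mathbf E[U_{k+1}\mid\mathcal A_k]\ge U_k\qquad\text{on }\{y_k\le y_*\}. \tag{29}$$
On this event put $y=y_k-V/n$ and $d=y_*-y+\gamma/\lambda$. Then $\gamma/\lambda\le d\le2m$, $\phi'(y)=\gamma/d$, and
$$e^{\phi(y)-\phi(y_k)}=\Big(1-\frac V{nd}\Big)^\gamma\ge1-\frac{\gamma V}{nd}.$$
Write $\Delta_j=D_k^j/L_j$, and set
$$A=\pm\nu\Delta_1+\frac\gamma d\Delta_2,\qquad b=\phi(y+\Delta_2)-\phi(y)-\frac\gamma d\Delta_2.$$
Then $U_{k+1}=U_ke^{\phi(y)-\phi(y_k)}e^{A+b}$.

On $(y-d/2,y+d/2)$ we have $\phi''\ge c\gamma/d^2$. By convexity and $\gamma\ge1$,
$$b\ge c\gamma\chi(|\Delta_2|/d)\ge c\chi(\sqrt\gamma\,|\Delta_2|/d).$$
Averaging the inequalities $e^{A+b}\ge1+A+b$ and $e^{A+b}\ge1+A+c\chi(|A|)$ gives
$$e^{A+b}\ge1+A+c\chi(|HD_k|),\qquad H=\begin{pmatrix}\pm\nu/L_1&\gamma/(dL_2)\\0&\sqrt\gamma/(dL_2)\end{pmatrix}.$$
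Here $\|H\|\le3\lambda\le m^{1/4}$ and $|\det H|=\gamma/(\sqrt{c_0}\,d)\ge m^{-3/2}$. The variable $A$ has conditional mean zero. By (24),
$$\mathbf E[U_{k+1}\mid\mathcal A_k]\ge U_k\Big(1-\frac{\gamma V}{nd}\Big)\Big(1+\frac{c\gamma}{\sqrt{c_0}\,nd}\Big).$$
Choose $c_0$ so that $c/\sqrt{c_0}\ge2V$. Since $\gamma V/(nd)\le\lambda V/n\le1/2$, this proves (29).

**Conclusion.** On $\{y_k>y_*\}$, Jensen's inequality and $\phi'\le2\lambda$ give
$$\mathbf E[U_{k+1}\mid\mathcal A_k]\ge(1-2\lambda V/n)U_k.$$
By Cauchy–Schwarz, (26) and (27),
$$\mathbf E[U_k;\,y_k>y_*]\le\big(\mathbf Ee^{2\nu|x_k|}\big)^{1/2}\big(\mathbf Ee^{10\lambda(y_k-y_*)}\big)^{1/2}\le2e^{-3\nu^2}. \tag{30}$$
Summing from $k_0$ to $n$, we obtain
$$\mathbf EU_n\ge e^{-2\nu^2}-4\lambda Ve^{-3\nu^2}.$$

For an upper bound on $\mathbf EU_n$, split into three events.

- The event $y_n>y_*$ contributes at most $2e^{-3\nu^2}$, by (30).
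- The event $y_*-1\le y_n\le y_*$ contributes at most $2e^{-3\nu^2}$, by $\phi\le0$ there, Cauchy–Schwarz and (28).
- If $y_n<y_*-1$, then $e^{\phi(y_n)}\le(\gamma/\lambda)^\gamma\le\delta^\gamma$. This event contributes at most $2e^{\nu^2}\delta^\gamma$.

Since $\nu^2\ge\sqrt\lambda$ and $\lambda$ is large, comparison gives $\delta^\gamma\ge e^{-4\nu^2}$. Equivalently,
$$4(L_1L_2)^2\ge c_0\log(1/\delta)\ge c\log\Theta.\qquad∎$$

**Lower bound in Theorem 1.** Let $\Theta=\min(\alpha_2,\log m)$, so that $\kappa=(\log\Theta)^{1/4}$. Take an optimal permutation and write $L=L_N(\alpha_1,\alpha_2)$. We may assume $L\le\kappa$.

The bounds (26) hold with $L_1=L_2=\max(L,1)$. To check this, use Young's inequality $tz\le z^{\alpha_j}+t^{\beta_j}$, together with $\beta_1\le2$ and
$$t^{\beta_2-1}\le e^{4/3}<4\qquad(1\le t\le e^\Theta).$$
For $\alpha_2=\infty$, the second bound in (26) is immediate.

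In particular $\max|Z|\le m^2$, and Lemma 6 with $H$ the identity gives
$$CL^2\ge\mathbf E|Z|^2\ge\sum_{k<n}\mathbf E|D_k|^2\ge c.$$
This proves $L\ge c\kappa$ when $\Theta<\Theta_0$. When $\Theta\ge\Theta_0$, Proposition 7 gives $\max(L,1)\ge c\kappa$. Combined with $L\ge c$, this completes the proof of Theorem 1. ∎

**Lower bound in Theorem 2.** Suppose (1) holds with $G(t)=o(\log\log t)$. Fix a large $\Theta$, independent of $N$, and put
$$L_1=K\sqrt{G(e^{2\Theta})},\qquad L_2=K.$$
For $1\le t\le e^\Theta$ and $z\ge0$,
$$\frac{tz}{\sqrt{G(e^{2\Theta})}}\le t^2+\frac{z^2}{G(z)}.$$
For $z\le e^{2\Theta}$ this follows from Young's inequality and monotonicity of $G$. For larger $z$ it follows from $tz\le z^{3/2}\le z^2/G(z)$.

Thus (26) holds. But $L_1L_2=o(\sqrt{\log\Theta})$ as $\Theta\to\infty$. For a sufficiently large fixed $\Theta$, this contradicts Proposition 7 on an event of probability $1-o(1)$. ∎
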